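\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\V}{\mathcal{V}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Regularity of CR maps between abstract CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the generic regularity problem for CR maps when neither the source nor the target is assumed to be embeddable. A CR map of class $C^{n'}$ from a minimal abstract CR manifold into an abstract CR manifold of CR dimension $n'$ without formal holomorphic curves is smooth on a dense open set. A $k$-nondegenerate map of class $C^k$ is smooth near every point of finite type. Earlier results in positive codimension required an embedded target and the microlocal extension property on the source. We show that this property can fail at every point of an abstract CR manifold of finite type.
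\end{abstract}

\maketitle

\section{Introduction}

This paper has two aims. We prove the smooth reflection principle for maps between abstract CR manifolds of arbitrary dimensions, and we show that the extension property behind the known proofs is not available in this generality.

The subject goes back to Fefferman's mapping theorem \cite{Fe} and to its proof by reflection, due to Nirenberg, Webster and Yang \cite{NWY}. For maps of positive codimension into strictly pseudoconvex real-analytic hypersurfaces, Forstneri\v{c} \cite{Fo} and Huang \cite{Hu} proved analyticity on a dense open set. Huang conjectured the corresponding statement for smooth strictly pseudoconvex hypersurfaces, and Berhanu and Xiao \cite{BX} proved it. For minimal CR submanifolds of complex space there are two general theorems. Lamel \cite{La} showed that $k$-nondegenerate CR maps of class $C^k$ are smooth. Lamel and Mir \cite{LM1} showed that a sufficiently differentiable CR map can be nowhere smooth only if formal complex varieties are tangent to its image to infinite order. Both results rest on Tumanov's theorem \cite{Tu} that CR functions on a minimal generic submanifold extend holomorphically to a wedge.

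Abstract CR manifolds need not embed, even locally \cite{Ni}, and for them the theory has had two gaps. The first concerns the source. Tumanov's theorem is replaced by a hypothesis, the \emph{microlocal extension property}: over the point considered, the wave front sets of all CR distributions lie in a closed convex cone containing no line. Under a hypothesis of this kind, Lamel's theorem was extended to abstract sources in \cite{BX}, and the theorem of Lamel and Mir in \cite{LM2}. The property holds if no nonzero characteristic covector has vanishing Levi form \cite[Theorem 2.9]{BX}, but this leaves open the case of general minimal manifolds. The second gap is that the target is embedded in all of these results. For abstract targets, complete systems give the smoothness of finitely nondegenerate CR diffeomorphisms of high initial regularity \cite{E,KZ}. Infinitesimal automorphisms which extend microlocally were treated by F\"urd\"os and Lamel \cite{FL} and by Lamel and Braun Rodrigues \cite{LBR}.

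Our first result closes both gaps. Manifolds and structures are $C^\infty$ throughout, and the terminology is recalled in Section~\ref{sec:cr}.

\begin{thm}\label{thm:generic}
Let $M$ be a minimal abstract CR manifold, let $M'$ be an abstract CR manifold of CR dimension $n'\geq1$, and let $F\colon M\to M'$ be a CR map of class $C^{n'}$. Suppose that $F$ is nowhere smooth on an open set $\Omega\subset M$. Then, for every $x$ in a dense open subset of $\Omega$, there is a formal holomorphic curve in $M'$ through $F(x)$ which is tangent to $F(M)$ to infinite order.

In particular, if $M'$ contains no formal holomorphic curve, then $F$ is smooth on a dense open subset of $M$.
\end{thm}

The choice $M'=\C^{n'}$ covers maps into arbitrary subsets of complex space. The proof only needs $M$ to be minimal at a dense set of points, and that condition is necessary (Remark~\ref{rmk:necessary}). A version with lower initial regularity, Theorem~\ref{thm:refined}, yields the statement of Huang's conjecture for all minimal abstract sources.

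\begin{cor}\label{cor:huang}
Let $(M,\V)$ be a minimal abstract CR manifold of CR dimension $n$, and let $M'$ be a strictly pseudoconvex abstract CR manifold of hypersurface type and CR dimension $n'\ge n$. Every CR map $M\to M'$ of class $C^{n'-n+1}$ whose differential is injective on $\V$ is smooth on a dense open set.
\end{cor}

For nondegenerate maps we obtain smoothness near a prescribed point.

\begin{thm}\label{thm:nondeg}
Let $F\colon M\to M'$ be a CR map of class $C^k$, $k\geq1$, between abstract CR manifolds. If $M$ is of finite type at $p$ and $F$ is $k$-nondegenerate at $p$, then $F$ is smooth near $p$.
\end{thm}

We do not know whether Theorem~\ref{thm:nondeg} also holds at minimal points of infinite type, as it does in the embedded case.

One might hope to remove the extension hypothesis by proving a microlocal version of Tumanov's theorem on abstract manifolds. This is impossible, even after passing to an open subset.

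\begin{thm}\label{thm:example}
For every $k\ge 0$ there is a six-dimensional abstract CR manifold $M$, of finite type at every point, with a CR function of class $C^k$ whose wave front set contains a pair of opposite covectors over every point. Thus the microlocal extension property fails at every point of $M$.
\end{thm}

What takes the place of wedge extension is the following theorem on separate regularity.

\begin{thm}\label{thm:separate}
Let $L_1,\dots,L_n$ be smooth complex vector fields whose real and imaginary parts satisfy H\"ormander's bracket condition. If $L_i^ku$ and $\bar L_i^ku$ belong to $L^2_{\mathrm{loc}}$ for all $i$ and all $k\geq0$, then $u$ is smooth.
\end{thm}

This statement belongs to the circle of ideas of maximal hypoellipticity \cite{HN}. We give an elementary proof in Sections~\ref{sec:words} and~\ref{sec:separate}.

Let us describe the remaining difficulty. A map into an abstract target has no components which are CR functions, and there are no holomorphic coordinates in which to write a reflection identity. We work instead with formal power series centred at the moving point $F(x)$, and single out those which can be differentiated indefinitely along $\overline\V$. The series of this kind with zero constant term serve as reflection identities. If they have full rank, Theorem~\ref{thm:separate} applies to the \emph{real} components of $F$. Otherwise their rank stabilizes, and they cut out a formal complex manifold. This alternative follows the scheme of \cite{Hu,BX,LM1}.

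\section{Abstract CR structures}\label{sec:cr}

We fix notation here and refer to \cite{BCH} for background. An \emph{abstract CR manifold} is a manifold $M$ with an involutive subbundle $\V\subset\C TM$ such that $\V\cap\overline\V=0$. The rank $n$ of $\V$ is the CR dimension, and $L_1,\dots,L_n$ will denote a local frame of $\V$. The annihilator of $\V$ is denoted by $T'M\subset\C T^*M$, and its real elements are the \emph{characteristic} covectors.

The manifold is of \emph{finite type} at $p$ if the $L_i$, the $\bar L_i$ and their iterated brackets span $\C T_pM$. It is \emph{minimal} at $p$ if $\V$ is not tangent to any submanifold of smaller dimension through $p$. It is minimal if this holds at every point.

\begin{rmk}\label{rmk:necessary}
The dimension of the span of the $L_i$, the $\bar L_i$ and their brackets is locally constant on a dense open set. Applying the Frobenius theorem there, we see that $M$ is minimal at a dense set of points if and only if it is of finite type on a dense open set. If this fails, some real coordinate $x_1$ is annihilated by $\V$ on an open set. Let $c$ be a smooth embedded arc in any target, and let $g$ be a nowhere smooth $C^m$ function with values in its parameter interval. Then $c(g(x_1))$ is a nowhere smooth CR map of class $C^m$.
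\end{rmk}

\subsection{CR maps and their degeneracy}

Let $(M',\V')$ have CR dimension $n'$ and real dimension $2n'+d'$, and put $N=n'+d'$, the rank of $T'M'$. A $C^1$ map $F\colon M\to M'$ is \emph{CR} if $F_*\V\subset\V'$.

The Lie derivative gives $T'M'$ a partial connection along $\V'$, and finite nondegeneracy can be expressed by applying it repeatedly to characteristic forms; see \cite{E,FL,LBR}. We use its pullback to $F^*T'M'$. For a section $L$ of $\V$, a smooth section $\omega$ of $T'M'$ and a $C^1$ function $a$ on $M$, it is given by
\begin{equation}\label{eq:lie}
\Lie_L(a\,\omega\circ F)=(La)\,\omega\circ F+a\,d\omega(F_*L,\cdot).
\end{equation}

\begin{defn}
Let $F$ be a CR map of class $C^m$ and let $0\le \ell\leq m$. We denote by $E_\ell(x)\subset T'_{F(x)}M'$ the span of the values at $x$ of the sections $\Lie_{L_{i_1}}\cdots\Lie_{L_{i_j}}(\theta\circ F)$, where $0\le j\leq\ell$ and $\theta$ is a smooth characteristic form. We put $\delta_\ell(x)=N-\dim E_\ell(x)$, and call $F$ \emph{$\ell$-nondegenerate} at $x$ if $\delta_\ell(x)=0$.
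\end{defn}

Note that $\delta_0=n'$. For embedded targets this is the nondegeneracy condition of \cite{La}, except that we do not require $\ell$ to be the least possible.

\begin{defn}
A \emph{formal holomorphic curve} in $M'$ through $q$ is, in local coordinates, a real formal power series $\gamma(t,\bar t)$, $t\in\C$, such that $\gamma(0)=q$, $d\gamma(0)$ is injective, and $(\gamma^*\omega)(\partial/\partial\bar t)=0$ for every smooth section $\omega$ of $T'M'$. It is \emph{tangent to infinite order} to a set $S$ if $\rho\circ\gamma=0$, as a formal series, for every smooth function $\rho$ which vanishes on $S$ near $q$.
\end{defn}

A real hypersurface of complex space which is of D'Angelo finite type contains no such curve.

\begin{exa}\label{exa:spc}
Let $M'$ be strictly pseudoconvex of hypersurface type, with a nonvanishing characteristic form $\theta$. A formal holomorphic curve would satisfy $\gamma^*\theta=0$, hence $\gamma^*d\theta=0$, contradicting the definiteness of the Levi form. If $F_*$ is injective on $\V$, then $\theta$ and the $n$ forms $d\theta(F_*L_i,\cdot)$ are independent, so $\delta_1=n'-n$.
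\end{exa}

It is convenient to place the target in an ambient space by a standard almost analytic extension.

\begin{lem}\label{lem:ambient}
Locally, $X=M'\times\R^{d'}_s$ carries an almost complex structure near $M'=\{s=0\}$ with the following properties.
\begin{enumerate}
\item $T^{0,1}X$ contains $\V'$ and is involutive modulo vector fields which vanish to infinite order on $M'$.
\item For $q\in M'$, restriction is an isomorphism from the $(1,0)$-covectors at $q$ onto $T'_qM'$. The forms $i\partial s_1,\dots,i\partial s_{d'}$ restrict to a frame of characteristic forms.
\end{enumerate}
\end{lem}

\begin{proof}
Choose coordinates $y=(y',y'')$ on $M'$ such that the $d'$ fields $\partial/\partial y''_l$ span a complement of $\V'\oplus\overline{\V'}$. By Borel's lemma, a smooth function $a(y)$ has an extension $\tilde a(y,s)$ whose Taylor series along $s=0$ is $\sum_\beta(is)^\beta\partial_{y''}^\beta a/\beta!$. Modulo functions flat on $M'$, the map $a\mapsto\tilde a$ is a ring homomorphism which commutes with $\partial_y$, and $(\partial_{y''_l}+i\partial_{s_l})\tilde a=0$.

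Extend the coefficients of a frame of $\V'$ in this way. Let $T^{0,1}X$ be spanned by the resulting fields and the fields $\partial_{y''_l}+i\partial_{s_l}$. Together with their conjugates they form a frame near $M'$, and (1) holds. Since $\C T_qM'+T^{0,1}_qX=\C T_qX$, restriction is injective on $(1,0)$-covectors, and it is onto $T'_qM'$ by dimension. Finally, $\partial s_l+\bar\partial s_l$ restricts to zero on $M'$, and $i\partial s_l(\partial_{y''_k})=\delta_{lk}/2$. This proves (2).
\end{proof}

\subsection{An example without microlocal extension}

The construction combines approximate solutions of the kind introduced by H\"ormander \cite{Ho} with the device of absorbing a right-hand side in an additional complex variable (compare \cite{Hi}).

\begin{proof}[Proof of Theorem~\ref{thm:example}]
On $(-1,1)_t\times\R^3_s$ consider
\[
L=\partial_t-i(\partial_{s_1}+2t\partial_{s_2}+3t^2\partial_{s_3}).
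\]
Let $(t_j,\epsilon_j)_{j\geq1}$ be a dense sequence in $(-1,1)\times\{\pm1\}$. Put $\lambda_j=j!$, $\xi(t)=(3t^2,-3t,1)$, and
\[
\xi^j=\epsilon_j\xi(t_j)+\tfrac2j(-2t_j,1,0),\qquad Q_j(t)=\epsilon_j(t-t_j)^3+\tfrac2j(t-t_j)^2.
\]
Then $L(i\xi^j\cdot s-Q_j)=0$, and $(t-t_j)^2/j\leq Q_j(t)\leq3(t-t_j)^2$ for $|t-t_j|\leq1/j$. Choose $\chi\in C_c^\infty(-1,1)$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-\frac12,\frac12]$, and set
\[
u(t,s)=\sum_{j\geq1}\lambda_j^{-k-1}\chi(j(t-t_j))\,e^{\lambda_j(i\xi^j\cdot s-Q_j(t))}.
\]
The series converges in $C^k$. When $L$ is applied to it, only the derivatives of the cutoffs remain, and $Q_j\geq1/(4j^3)$ on their supports. Hence $f=Lu$ is smooth.

We claim that $(0,\epsilon\xi(t_0))$ belongs to $\WF(u)$ over any point $(t_0,s_0)$, for both signs $\epsilon$. Let $a(t)b(s)$ be a test function with arbitrarily small support near that point, with $a\geq0$, $a=1$ near $t_0$, and $\int b=1$. The Fourier transform of $abu$ at $(0,\lambda_j\xi^j)$ is
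\[
\sum_l\lambda_l^{-k-1}\,\hat b(\lambda_j\xi^j-\lambda_l\xi^l)\int a(t)\chi(l(t-t_l))e^{-\lambda_lQ_l(t)}\,dt.
\]
Let $j\to\infty$ along a subsequence with $t_j\to t_0$ and $\epsilon_j=\epsilon$, so that $\xi^j\to\epsilon\xi(t_0)$. The term $l=j$ is at least $c\lambda_j^{-k-3/2}$ for some $c>0$. Looking at third components gives $|\lambda_j\xi^j-\lambda_l\xi^l|\geq\lambda_j/2$ for $l\neq j$, so the sum of the other terms decreases rapidly in $\lambda_j$. The claim follows.

On $M=(-1,1)\times\R^3\times\C_w$, the commuting fields $L+f\partial_w$ and $\partial_{\bar w}$ span a CR structure. It is of finite type, because $L$, $\bar L$ and their brackets of length at most three span all directions in $(t,s)$. The function $w-u$ is CR and has the required wave front set.
\end{proof}

\section{Formal series along a map}\label{sec:series}

In this section and the next, $F\colon M\to M'$ is a CR map of class $C^m$, $m\geq1$. We work locally and shrink open subsets of $M$ without comment. We identify the manifold $X$ of Lemma~\ref{lem:ambient} with an open subset of $\R^{2N}$, so that $F$ has real components $F_1,\dots,F_{2N}$.

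A \emph{$C^j$ series} is a formal power series
\[
\psi(x,\eta)=\sum_\alpha\psi_\alpha(x)\eta^\alpha,\qquad\eta=(\eta_1,\dots,\eta_{2N}),
\]
whose coefficients are complex $C^j$ functions on a common open subset of $M$. We regard $\psi(x,\cdot)$ as a formal function on $X$ at $F(x)$. Accordingly, we write $\psi|_0$ for its constant term and $d\psi(x)\in\C T^*_{F(x)}X$ for its linear term. Conjugation acts on the coefficients. A smooth function $\rho$ on $X$ defines the $C^m$ series
\[
\hat\rho(x,\eta)=\sum_\alpha\frac{\partial^\alpha\rho(F(x))}{\alpha!}\,\eta^\alpha.
\]
Smooth vector fields on $X$ act on series through the expansions of their coefficients.

For a smooth complex vector field $Y$ on $M$ we put
\[
\nabla_Y\psi=Y\psi-\sum_a(YF_a)\,\partial_{\eta_a}\psi.
\]
Here $Y$ acts on the coefficients, in the sense of distributions if they are only continuous. By the chain rule $\nabla_Y\hat\rho=0$, so on $C^1$ series $\nabla_Y$ commutes with smooth vector fields on $X$. We also have $\overline{\nabla_Y\psi}=\nabla_{\bar Y}\bar\psi$ and
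\begin{equation}\label{eq:chain}
Y(\psi|_0)=(\nabla_Y\psi)|_0+d\psi(F_*Y).
\end{equation}

\begin{defn}
For $0\leq j\leq m$, let $\cR_j$ consist of the $C^j$ series $\psi$ such that all the series $\nabla_{\bar L_{i_1}}\cdots\nabla_{\bar L_{i_k}}\psi$, $k\geq1$, are again $C^j$. The elements of $\cI_j=\{\psi\in\cR_j:\psi|_0\equiv0\}$ are called \emph{relations}.
\end{defn}

\begin{lem}\label{lem:ring}
$\cR_j$ is an algebra which contains every $\hat\rho$ and is stable under $\partial_{\eta_a}$. Its elements with nowhere vanishing constant term are invertible in it. If $j\geq1$, then $\nabla_Y\cR_j\subset\cR_{j-1}$ for every smooth vector field $Y$.
\end{lem}

\begin{proof}
If $a$ and $Ya$ are continuous functions, Friedrichs' lemma shows that the mollifications of $a$ satisfy $a_\epsilon\to a$ and $Ya_\epsilon\to Ya$ locally uniformly. The product and quotient rules for $Y$ therefore hold for such functions. For $Y=\bar L_i$ this applies to the coefficients of elements of $\cR_j$, so $\nabla_{\bar L_i}$ obeys these rules on $\cR_j$. It also commutes with $\partial_{\eta_a}$. This gives all assertions but the last.

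For a $C^1$ series $\psi$ we have, in the sense of distributions,
\[
\nabla_{\bar L_i}\nabla_Y\psi=\nabla_Y\nabla_{\bar L_i}\psi+\nabla_{[\bar L_i,Y]}\psi.
\]
For smooth $F$ and $\psi$ this is a direct computation, valid for any map into $\R^{2N}$. The general case follows by approximating $F$ and the coefficients of $\psi$ in $C^1$. Thus the finite sums of series $\nabla_Y\psi$, with $Y$ smooth and $\psi\in\cR_j$, form a space of $C^{j-1}$ series which is stable under every $\nabla_{\bar L_i}$.
\end{proof}

Let $g=(g_1,\dots,g_r)$ be $C^j$ series with zero constant terms and pointwise independent linear terms. They define a \emph{$C^j$ family} $\Sigma=\{g=0\}$ of formal submanifolds of $(\C^{2N},0)$. After reordering the variables as $\eta=(\eta',\eta'')$, the formal implicit function theorem gives \emph{normal generators} $\eta''-\varphi(x,\eta')$ of the same ideal, where $\varphi$ is a $C^j$ series. A series $\psi$ \emph{vanishes on $\Sigma$} if $\psi(x,\eta',\varphi(x,\eta'))=0$. A $C^j$ series with this property is a combination of the $g_a$ with $C^j$ series as coefficients.

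The next lemma is our source of relations.

\begin{lem}\label{lem:parallel}
Let $\{g=0\}$ be a $C^j$ family, $1\leq j\leq m$, on which all the series $\nabla_{L_i}g_a$ vanish. Then the normal generators of the conjugate family $\{\bar g=0\}$ belong to $\cI_j$.
\end{lem}

\begin{proof}
Let $h=\eta''-\varphi(x,\eta')$ be these generators. By conjugation and the product rule, $\nabla_{\bar L_i}h$ vanishes on $\{h=0\}$. But $\nabla_{\bar L_i}h$ does not involve the variables $\eta''$. Hence it is zero.
\end{proof}

\section{The sheaves of relations}

Let $A_1,\dots,A_N$ be a frame of $T^{1,0}X$. We call a series \emph{holomorphic} if it is annihilated by $\bar A_1,\dots,\bar A_N$. By Lemma~\ref{lem:ambient}, the expansions of these fields at $F(x)$ form an involutive system. The formal Frobenius theorem therefore gives holomorphic series $Z=(Z_1,\dots,Z_N)$ with zero constant terms and independent linear terms. We normalize $Z$ to equal fixed linear coordinates on a fixed subspace of $\C^{2N}$ complementary to $T^{0,1}_{F(x)}X$. Its coefficients are then determined recursively by the Taylor coefficients of the $\bar A_a$ at $F(x)$, and they are of class $C^m$.

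The series $(Z,\bar Z)$ are formal coordinates, and a series is holomorphic exactly when it depends on $Z$ alone. Each $\nabla_{L_i}Z_a$ is holomorphic. Its constant term vanishes by \eqref{eq:chain}, since $F_*L_i$ is of type $(0,1)$. It therefore vanishes on $\{Z=0\}$. By Lemma~\ref{lem:parallel}, the family $\{\bar Z=0\}$ has generators
\[
\sigma_1,\dots,\sigma_N\in\cI_m.
\]
Their linear terms span the $(0,1)$-covectors.

\begin{defn}
For $0\leq j\leq m$, let $K_j(x)$ be the common kernel of the covectors $d\psi(x)$, where $\psi$ runs through the elements of $\cI_j$ defined near $x$. Put $\kappa_j(x)=\dim K_j(x)$.
\end{defn}

The functions $\kappa_j$ are upper semicontinuous, and because of the relations $\sigma_a$ we have
\[
K_0(x)\subset K_1(x)\subset\dots\subset K_m(x)\subset T^{1,0}_{F(x)}X.
\]

The operator $\nabla_{L_i}$ need not preserve relations, so we correct it. The matrix $(\bar A_b\sigma_a)$ is invertible over $\cR_m$. By Lemma~\ref{lem:ring} there are unique $\lambda_{ib}\in\cR_{m-1}$ such that
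\[
D_i=\nabla_{L_i}+\Lambda_i,\qquad\Lambda_i=\sum_b\lambda_{ib}\bar A_b,
\]
annihilates every $\sigma_a$. For a series $\psi$, let $\partial\psi$ be the $(1,0)$-part of $d\psi$, and let $\pi(\psi)$ be the restriction of $\partial\psi$ to $M'$. This is a section of $F^*T'M'$.

\begin{lem}\label{lem:D}
If $\psi\in\cI_j$ and $j\geq1$, then $D_i\psi\in\cI_{j-1}$ and $\pi(D_i\psi)=\Lie_{L_i}\pi(\psi)$. Consequently
\[
\kappa_{m-\ell}\leq\delta_\ell,\qquad0\leq\ell\leq m.
\]
\end{lem}

\begin{proof}
Comparing $(D_i\sigma_a)|_0=0$ with \eqref{eq:chain} gives $d\sigma_a(\Lambda_i|_0)=d\sigma_a(F_*L_i)$ for all $a$. Both vectors are of type $(0,1)$, so $\Lambda_i|_0=F_*L_i$. Thus \eqref{eq:chain} becomes
\begin{equation}\label{eq:D0}
(D_i\phi)|_0=L_i(\phi|_0)
\end{equation}
for every $C^1$ series $\phi$. With Lemma~\ref{lem:ring}, this shows that $D_i\psi\in\cI_{j-1}$.

On $C^1$ series we have $A_aD_i-D_iA_a=[A_a,\Lambda_i]$. Since $A_a\bar Z=0$, the series $A_a\sigma_c$ vanishes on $\{\sigma=0\}$. So does $D_iA_a\sigma_c$, because $D_i\sigma=0$. Hence $([A_a,\Lambda_i]\sigma_c)|_0=0$ for all $c$, which means that $[A_a,\Lambda_i]|_0$ is of type $(1,0)$. On this vector $d\psi$ and $\partial\psi$ agree. Using \eqref{eq:D0} for $\phi=A_a\psi$, we obtain
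\[
\partial(D_i\psi)(A_a)=L_i\bigl(\partial\psi(A_a)\bigr)+\sum_b\lambda_{ib}|_0\;\partial\psi([A_a,\bar A_b]).
\]
The $(1,0)$-forms $\omega^c$ dual to the $A_a$ satisfy $d\omega^c(\bar A_b,A_a)=\omega^c([A_a,\bar A_b])$, and $d\omega^c(\bar A_b,\bar A_a)=0$ on $M'$. The last display is therefore formula \eqref{eq:lie} written in this coframe.

Finally, the defining functions $s_l$ of $M'$ give relations $\hat s_l\in\cI_m$. By Lemma~\ref{lem:ambient}(2) and the Leibniz rule, $E_\ell(x)$ is spanned by the covectors $\pi(D_{i_1}\cdots D_{i_k}\hat s_l)(x)$ with $k\leq\ell$. All these series lie in $\cI_{m-\ell}$, which proves the inequality.
\end{proof}

We now treat the two cases of the alternative described in the introduction.

\begin{prop}\label{prop:full}
If $\kappa_0(p)=0$ and $M$ is of finite type at $p$, then $F$ is smooth near $p$.
\end{prop}

\begin{proof}
Choose $\psi=(\psi_1,\dots,\psi_{2N})$ in $\cI_0$ with independent linear terms near $p$. The Jacobian matrix $\psi_\eta$ is invertible over $\cR_0$, and \eqref{eq:chain} gives
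\[
\bar L_iF=-\bigl(\psi_\eta^{-1}\nabla_{\bar L_i}\psi\bigr)\big|_0.
\]
On a fixed small neighbourhood of $p$, let $\mathcal A$ be the algebra of constant terms of elements of $\cR_0$. It consists of continuous functions, and it contains the $F_a$ and the $\bar L_iF_a$. By \eqref{eq:chain} it is stable under every $\bar L_i$. Hence $\bar L_i^kF_a$ is continuous for all $k$. Since $F_a$ is real, so is $L_i^kF_a$. Theorem~\ref{thm:separate} now applies.
\end{proof}

\begin{prop}\label{prop:stable}
Suppose that $1\leq j\leq m$ and that $\kappa_{j-1}$ and $\kappa_j$ are equal to the same constant $\kappa>0$ near $p$. Then there is a formal holomorphic curve in $M'$ through $F(p)$ which is tangent to $F(M)$ to infinite order.
\end{prop}

\begin{proof}
Complete $\sigma_1,\dots,\sigma_N$ to a system $g$ of $2N-\kappa$ elements of $\cI_j$ with independent linear terms, and put $\Sigma=\{g=0\}$. Near $p$, the kernel of $dg(x)$ is $K_j(x)=K_{j-1}(x)$.

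\emph{Step 1: every element of $\cI_{j-1}$ vanishes on $\Sigma$.}
Split $\eta=(\eta',\eta'')$ so that $g_{\eta''}$ is invertible, and put
\[
W_c=\partial_{\eta'_c}-\bigl(g_{\eta''}^{-1}g_{\eta'_c}\bigr)\cdot\partial_{\eta''},\qquad c=1,\dots,\kappa.
\]
These fields have coefficients in $\cR_j$, and their values at $\eta=0$ lie in $K_{j-1}(x)$. They therefore map $\cI_{j-1}$ into itself. When $\Sigma$ is parametrized by $\eta'$, the field $W_c$ restricts to $\partial_{\eta'_c}$. So, for $\psi\in\cI_{j-1}$, all derivatives of $\psi|_\Sigma$ have zero constant term.

\emph{Step 2: the conjugate equations are relations.}
Since $\Sigma\subset\{\bar Z=0\}$, we can write
\[
\Sigma=\{\bar Z=0,\ f=0\},
\]
where $f$ is a system of $N-\kappa$ holomorphic $C^j$ series with independent linear terms. To obtain $f$, express the last $N-\kappa$ components of $g$ in the coordinates $(Z,\bar Z)$ and set $\bar Z=0$.

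By Lemma~\ref{lem:D} and Step~1, $D_ig$ vanishes on $\Sigma$, and hence so does $D_if$. Now $\Lambda_if=0$, so $D_if=\nabla_{L_i}f$, and this series is holomorphic. A series in $Z$ alone which vanishes on $\Sigma$ vanishes on $\{f=0\}$. Lemma~\ref{lem:parallel} therefore shows that $\{\bar f=0\}$ has generators $h_1,\dots,h_{N-\kappa}\in\cI_j$.

\emph{Step 3: if $\rho$ is smooth near $F(p)$ in $X$ and $\rho\circ F=0$ near $p$, then $\hat\rho$ vanishes on $P=\{f=0,\ \bar f=0\}$.}
The matrix $(\bar A_bh_a)$ has entries in $\cR_j$, and its constant term has rank $N-\kappa$. Hence there are combinations $B_1,\dots,B_\kappa$ of the $\bar A_b$, with coefficients in $\cR_j$, which annihilate $h$ and are independent at $\eta=0$. They also annihilate $Z$ and $f$. Thus they are tangent both to $P$ and to
\[
\overline\Sigma=\{Z=0,\ \bar f=0\}.
\]
The conjugate of $\hat\rho$ is the expansion of $\bar\rho$, which is a relation. By Step~1 it vanishes on $\Sigma$, so $\hat\rho$ vanishes on $\overline\Sigma$. Every series $B_{c_1}\cdots B_{c_k}\hat\rho$ then vanishes on $\overline\Sigma$, and in particular has zero constant term. It thus belongs to $\cI_j$. By Step~1 again, it vanishes on $\Sigma$.

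The family $P$ is the product of a formal submanifold in the variables $Z$ and its conjugate in the variables $\bar Z$. Choose coordinates $z$ and $\zeta$ on the two factors, so that $\Sigma=\{\zeta=0\}$ in $P$. On $P$ the $B_c$ generate the same module as the $\partial/\partial\zeta_c$. So all $\zeta$-derivatives of $\hat\rho|_P$ vanish on $\{\zeta=0\}$, and $\hat\rho|_P=0$.

\emph{Step 4: the curve.}
Fix $x=p$ and view $f$ as a series in $Z$. Since $\kappa>0$, there is a formal curve $c(t)$ in $(\C^N,0)$ with $f(c(t))=0$ and $c'(0)\neq0$. The equations $Z=c(t)$ and $\bar Z=\bar c(\bar t)$ define a real formal immersion $\gamma(t,\bar t)$ into $X$ at $F(p)$, and $\partial\gamma/\partial\bar t$ is of type $(0,1)$. Step~3, applied to the functions $s_l$, shows that $\gamma$ takes its values in $M'$. By Lemma~\ref{lem:ambient}(2) it is a formal holomorphic curve there. Step~3, applied to extensions of smooth functions on $M'$ which vanish on $F(M)$ near $F(p)$, gives the tangency.
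\end{proof}

\section{Regularity of CR maps}

Theorem~\ref{thm:nondeg} follows at once. With $m=\ell=k$, Lemma~\ref{lem:D} gives $\kappa_0(p)\leq\delta_k(p)=0$, and Proposition~\ref{prop:full} applies. The generic results are contained in the next statement.

\begin{thm}\label{thm:refined}
Let $F\colon M\to M'$ be a CR map of class $C^m$, $m\geq1$, between abstract CR manifolds, and suppose that $M$ is minimal at a dense set of points. Assume that $\delta_\ell\leq m-\ell$ on $M$ for some $0\leq\ell\leq m$. If $F$ is nowhere smooth on an open set $\Omega$, then for all $x$ in a dense open subset of $\Omega$ there is a formal holomorphic curve in $M'$ through $F(x)$ which is tangent to $F(M)$ to infinite order.
\end{thm}

\begin{proof}
By Remark~\ref{rmk:necessary} and semicontinuity, every nonempty open subset of $\Omega$ contains a nonempty open set on which $M$ is of finite type and $\kappa_0,\dots,\kappa_m$ are defined and constant. There Proposition~\ref{prop:full} and Lemma~\ref{lem:D} give
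\[
1\leq\kappa_0\leq\kappa_1\leq\dots\leq\kappa_{m-\ell}\leq m-\ell.
\]
These $m-\ell+1$ integers cannot all be distinct. Hence $\kappa_{j-1}=\kappa_j>0$ for some $j$, and Proposition~\ref{prop:stable} applies at every point of that open set.
\end{proof}

Theorem~\ref{thm:generic} is the case $\ell=0$, $m=n'$; for its last assertion, take $\Omega$ to be the interior of the singular support of $F$. Corollary~\ref{cor:huang} is the case $\ell=1$, $m=n'-n+1$, combined with Example~\ref{exa:spc}. It remains to prove Theorem~\ref{thm:separate}.

\section{Iterated derivatives along bracket generating vector fields}\label{sec:words}

We need one analytic and one algebraic lemma. Let $L_1,\dots,L_n$ be as in Theorem~\ref{thm:separate}, and fix a point $p$. Let $\cP_k$ be the space of germs at $p$ of combinations, with smooth coefficients, of words of length at most $k$ in the $L_i$ and $\bar L_i$. We may equally use words in their real and imaginary parts. We have $\cP_k\cP_l\subset\cP_{k+l}$. By the bracket condition, there is an $r\geq1$ such that $\cP_r$ contains all smooth vector fields.

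For a distribution $v$ defined near $p$, put
\[
s(v)=\sup\{a\in\R: v\in H^a\text{ near }p\},\qquad s_k(v)=\min_{P\in\cP_k}s(Pv).
\]
The minimum is attained on one of the finitely many words.

\begin{lem}\label{lem:slope}
If $s(v)<\infty$, the differences $s_k(v)-s_{k+1}(v)$ form a nondecreasing sequence with a limit $\vartheta(v)\in[1/r,1]$. In particular,
\[
s_k(v)\geq s(v)-k\vartheta(v),\qquad\lim_{k\to\infty}\frac{s_k(v)}{k}=-\vartheta(v).
\]
\end{lem}

\begin{proof}
Write $s_k=s_k(v)$. Clearly $0\leq s_k-s_{k+1}\leq1$. Since $\cP_r$ contains all first order derivatives, $s_k\geq s_{k+r}+1$. It therefore suffices to prove that $2s_k\geq s_{k-1}+s_{k+1}$ for $k\geq1$.

Let $w=Pv$ with $P\in\cP_{k-1}$, and let $T$ be the real or imaginary part of some $L_i$. Put $a=s_{k-1}-\epsilon$ and $b=s_{k+1}-\epsilon$, where $\epsilon>0$. Then $b\leq a$, and near $p$ we have $w\in H^a$ and $T^2w\in H^b$. If $\phi_t$ is the flow of $T$, Taylor's formula reads
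\[
Tw=\frac{\phi_t^*w-w}{t}-t\int_0^1(1-\tau)\,\phi_{\tau t}^*T^2w\,d\tau.
\]
Let $\chi$ be a cutoff function with small support, equal to $1$ near $p$. For some $t_0>0$ and all $0<t\leq t_0$, the formula gives $\chi Tw=w_1+w_2$ with $\|w_1\|_{H^a}\leq C/t$ and $\|w_2\|_{H^b}\leq Ct$. For $\lambda\geq1$, the $L^2$ norm of the Fourier transform of $\chi Tw$ on $\{\lambda\leq|\xi|\leq2\lambda\}$ is thus at most
\[
C'(t^{-1}\lambda^{-a}+t\lambda^{-b}).
\]
With $t=t_0\lambda^{(b-a)/2}$ this is $O(\lambda^{-(a+b)/2})$. Hence $s(Tw)\geq(a+b)/2$. Letting $\epsilon\to0$ proves the inequality.
\end{proof}

The algebraic lemma is a quantitative relative of the finite dimensionality of spaces of horizontally polynomial functions on Lie groups, proved by Antonelli and Le Donne \cite{ALD}. What matters for us is that the bound is linear in the exponent.

\begin{lem}\label{lem:algebra}
There is an integer $C\geq1$ such that, for every $k\geq1$,
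\[
\cP_{Ck}=\sum_i\cP_{(C-1)k}L_i^k+\sum_i\cP_{(C-1)k}\bar L_i^k+\cP_{Ck-1}.
\]
\end{lem}

\begin{proof}
Let $\mathfrak g$ be the free nilpotent complex Lie algebra of step $r$ on generators $e_1,\dots,e_{2n}$. Its enveloping algebra $U$ is graded by word length. Consider the graded module $\cN=U/\sum_iUe_i^k$, and let $v$ be the class of $1$. Let $\cN_l$ be the span of the words of length at most $l$ applied to $v$. We first show that $\cN=\cN_{Ck-1}$ for some $C$ independent of $k$.

Since $(\ad e_i)^r=0$ on $\mathfrak g$, the operator $(\ad e_i)^{rl+1}$ annihilates every word $W$ of length at most $l$. The identity
\[
e_i^qWv=\sum_a\binom qa\bigl((\ad e_i)^aW\bigr)e_i^{q-a}v
\]
then shows that
\begin{equation}\label{eq:nil}
e_i^{k+rl}\cN_l=0.
\end{equation}
So $\exp(te_i)$ is a well defined linear automorphism of $\cN$ which maps $\cN_l$ into $\cN_{k+(r+1)l}$. It conjugates the action of $Y\in\mathfrak g$ into that of $\exp(t\ad e_i)Y$.

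The elements
\[
Y=\exp(t_1\ad e_{i_1})\cdots\exp(t_q\ad e_{i_q})\,e_i
\]
span $\mathfrak g$, because their span contains the generators and is stable under every $\ad e_j$. Fix a basis $Y_1,\dots,Y_d$ of $\mathfrak g$ consisting of such elements, independently of $k$. Each $Y_a$ acts on $\cN$ as $Ge_iG^{-1}$, where $G$ is a product of a fixed number of exponentials. We have $G^{-1}v\in\cN_{C_1k}$, and so \eqref{eq:nil} gives
\[
Y_a^{C_2k}v=0,\qquad a=1,\dots,d,
\]
with integers $C_1,C_2\geq1$ independent of $k$.

A product of at least $dC_2k$ basis elements contains some $Y_a$ at least $C_2k$ times. Modulo products with fewer factors, we may move these to the right, where they annihilate $v$. By induction, $\cN$ is spanned by the products of fewer than $dC_2k$ basis elements applied to $v$. Each $Y_a$ is a combination of words of length at most $r$, so $\cN=\cN_{Ck-1}$ with $C=rdC_2$.

As $\cN$ is graded, every word of length $Ck$ lies in $\sum_iUe_i^k$. Now $U$ is the quotient of the free associative algebra by the two-sided ideal generated by the brackets of length $r+1$. So in the free algebra such a word is a combination of terms $We_i^k$ and $W'BW''$, all homogeneous of degree $Ck$, where $W,W',W''$ are words and $B$ is a bracket of length $r+1$. Substitute the fields $L_i$ and $\bar L_i$ for the generators. Then $B$ becomes a vector field, which belongs to $\cP_r$. Hence $W'BW''$ becomes an element of $\cP_{Ck-1}$.
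\end{proof}

\section{Proof of Theorem~\ref{thm:separate}}\label{sec:separate}

Suppose that $s(u)<\infty$ at some point $p$, and let $\vartheta=\vartheta(u)>0$ be given by Lemma~\ref{lem:slope}. Let $v$ be one of the distributions $L_i^ku$ or $\bar L_i^ku$. We claim that
\[
s_l(v)\geq-l\vartheta\qquad\text{for all }l\geq0.
\]
This is clear if $s(v)=\infty$. Otherwise, the inequality $s_l(v)\geq s_{l+k}(u)$ gives $\vartheta(v)\leq\vartheta$ on dividing by $l$ and letting $l\to\infty$. Since $s(v)\geq0$ by hypothesis, the claim follows from Lemma~\ref{lem:slope}.

Lemma~\ref{lem:algebra} now yields
\[
s_{Ck}(u)\geq\min\bigl\{-(C-1)k\vartheta,\ s_{Ck-1}(u)\bigr\}.
\]
Because $\vartheta>0$, we have $s_{Ck}(u)<s_{Ck-1}(u)$ for large $k$, and therefore $s_{Ck}(u)\geq-(C-1)k\vartheta$. Dividing by $k$ and letting $k\to\infty$ gives $-C\vartheta\geq-(C-1)\vartheta$, a contradiction.

Thus $s(u)=\infty$ at every point. So $u$ belongs to $H^a_{\mathrm{loc}}$ for every $a$, and is smooth. \qed

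\end{document}
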